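\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cH}{\overline{\mathbb{H}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Conformal dimension of SLE and Brownian traces]{Quasisymmetric distortion and conformal dimension of SLE and Brownian traces}
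\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle two conjectures of Binder, Hakobyan and Li on the conformal dimension of random curves. Contrary to their prediction, the $\SLE_\kappa$ trace is not minimal for conformal dimension for any $0<\kappa<8$, and its conformal dimension equals one when $\kappa\le4$. In agreement with their prediction for large $d$, the Brownian trace in $\R^d$ is not minimal for any $d\ge3$, and its conformal dimension equals one when $d\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

A quasiconformal map can change the Hausdorff dimension of a set, but only by an amount controlled by its dilatation. This was discovered by Gehring and V\"ais\"al\"a \cite{GV}, and the optimal planar bounds are due to Astala \cite{Astala}. Kaufman \cite{Kaufman} treated box-counting and packing dimension by subdividing cubes until their images become small. Chrontsios Garitsis and Tyson \cite{CGT} recently ran this argument at the locations and scales where a set is thinnest, and obtained distortion bounds for the lower dimension and the lower spectrum.

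If no bound on the distortion is imposed, one is led to Pansu's {\it conformal dimension} \cite{Pansu}. For a metric space $X$, this is the infimum $\Cdim_HX$ of the Hausdorff dimensions of all quasisymmetric images of $X$. The space is {\it minimal} if $\Cdim_HX=\dim_HX$. Products of compact Euclidean sets with an interval are minimal \cite{BT}, whereas spaces of dimension strictly between zero and one never are \cite{Kovalev}. The monograph \cite{MT} gives an account of the theory and of its role in geometric group theory.

Few random spaces have been analyzed from this point of view. Rossi and Suomala \cite{RoSu} showed that fractal percolation is not minimal. Binder, Hakobyan and Li \cite{BHL} showed that the graph of linear Brownian motion is minimal. Miller and Tian computed the conformal dimensions of the Brownian sphere \cite{MiTi1} and the Brownian tree \cite{MiTi2}. The closing section of \cite{BHL} asks for the conformal dimension of the Brownian trace in $\R^d$, and contains the following two conjectures.
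\begin{itemize}
\item[(I)] For $0<\kappa<8$, the trace of the Schramm--Loewner evolution $\SLE_\kappa$ is almost surely minimal, so that its conformal dimension is $1+\kappa/8$.
\item[(II)] For all sufficiently large $d$, the Brownian trace in $\R^d$ is almost surely not minimal.
\end{itemize}
Cai, Li and Mesikepp \cite{CLM} proved that Brownian motion and SLE are not quasiarcs. To our knowledge, no nontrivial bound on the conformal dimension was available in any of the cases covered by (I) and (II).

Our first main result disproves (I) for every value of $\kappa$. We write $\Cdim_P$ for the variant of conformal dimension defined with packing dimension.

\begin{theorem}\label{thm:SLE}
Let $X$ be the trace of chordal $\SLE_\kappa$ from $0$ to $\infty$ in the upper half-plane.

\smallskip
\noindent (a) If $0<\kappa\le4$, then almost surely $\Cdim_HX=\Cdim_PX=1$.

\noindent (b) If $0<\kappa<8$, there is a constant $\Delta_\kappa<1+\kappa/8$ such that almost surely $\Cdim_HX\le\Delta_\kappa$.
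\end{theorem}

Our second main result proves (II) in every transient dimension.

\begin{theorem}\label{thm:BM}
Let $X$ be the trace of Brownian motion in $\R^d$.

\smallskip
\noindent (a) If $d\ge4$, then almost surely $\Cdim_HX=\Cdim_PX=1$.

\noindent (b) If $d=3$, there is a constant $\Delta<2$ such that almost surely $\Cdim_HX\le\Delta$.
\end{theorem}

Both theorems concern the entire unbounded trace, so the upper bounds pass to all of its subsets. We do not determine the exact value when $d=3$ or $4<\kappa<8$. For $\kappa$ near $8$ the trace contains a topological Sierpi\'nski carpet \cite{LZ}, and the finite cuts used for part (a) are not available.

The main probabilistic input may be of independent interest. It bounds the total number of crossings of infinitely many concentric annuli.

\begin{theorem}\label{thm:crossings}
Let $0<\kappa<8$. There is $\Lambda=\Lambda(\kappa)\ge100$ with the following property. If the closed disc $B(z,r)$ lies in the upper half-plane, and $\cN(z,r)$ is the total number of crossings by $\SLE_\kappa$ of the annuli $\{\Lambda^{-j-1}r\le|w-z|\le\Lambda^{-j}r\}$, $j\ge0$, then
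\begin{equation}\label{eq:crossings}
\Prob(\cN(z,r)\ge m)\le2^{-m}\qquad\mbox{for all }m\in\N.
\end{equation}
\end{theorem}

We close the Introduction with some comments on the method and its sources. The idea we take from \cite{CGT}, where it is developed from \cite{Kaufman}, is to split dyadic cubes into {\it major} and {\it minor} ones and to bound the major cubes of all generations at once by a single energy integral. To prove Theorem~\ref{thm:crossings} we apply it to a truncation of $\log|f-z|$, where $f$ uniformizes the domain left by the past of the curve. The Dirichlet energy of this function is small however rough that domain may be. The future of the curve is then unlikely to meet any major square. The same stopping-time count, applied to a discrete energy which is finite because most scales are thin, gives the packing dimension bound. Unlike in \cite{CGT}, the mapping is not given in advance. It has to be built from the thin scales, and it must remain quasisymmetric across all the others.

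Several further ingredients have precedents. The weights in Section~\ref{subsec:thin} and their regularization follow Carrasco Piaggio \cite{CP1}; see also \cite{KL}. Cut points were used to obtain conformal dimension one in \cite{CP2}, \cite{Kinneberg} and \cite{MiTi2}. The spaces treated there by this method are linearly connected, which ours are not. Section~\ref{subsec:flat} is a non-uniform version of the principle of Tyson and Wu \cite{TW} that sets without approximate segments are snowflakes. For random curves, the scarcity of straight runs was exploited by Aizenman and Burchard \cite{AB}. The counter $\Phi$ in Section~\ref{sec:crossings} is modelled on the index of Kemppainen and Smirnov \cite{KS}, who estimate crossings of a single annulus.

Section~\ref{sec:background} fixes notation and collects the facts we quote. Section~\ref{sec:criteria} contains two deterministic criteria for lowering dimension. Theorem~\ref{thm:crossings} is proved in Section~\ref{sec:crossings}. In Section~\ref{sec:applications} we verify the criteria and deduce Theorems~\ref{thm:SLE} and~\ref{thm:BM}.

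\section{Background}\label{sec:background}

We write $B(x,r)$ for a closed ball, $B(E,r)$ for the closed $r$-neighborhood of a set, and $A(z,r,R)=\{w:r\le|w-z|\le R\}$. A {\it crossing} of $A(z,r,R)$ by a path $\gamma$ is a time interval whose endpoints are mapped to different boundary spheres and whose interior is mapped into the open annulus.

\begin{definition}
A path $\gamma$ is {\it $(\rho,\lambda)$-separated in} a set $A$ if $\diam\gamma[s,t]\le\rho$ whenever $s\le t$, $|\gamma(s)-\gamma(t)|\le\lambda$, and at least one of $\gamma(s),\gamma(t)$ lies in $A$.
\end{definition}

This property persists when $\lambda$ is decreased or $\rho$ is increased.

\subsection{Quasisymmetric metrics}

A metric $\varrho$ on $X\subset\R^d$ is {\it quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with $\varrho(x,y)/\varrho(x,z)\le\eta(|x-y|/|x-z|)$ for all distinct $x,y,z\in X$.

Given $b\ge2$, we always write $r_n=b^{-n}$. The {\it level} of a pair $x\ne y$ is the least $n\ge0$ with $|x-y|>r_{n+1}$. A {\it chain} is a finite sequence in $X$ whose consecutive points are distinct. Consecutive pairs are its {\it steps}. If $c$ is a symmetric function of pairs, the {\it cost} $c(\Gamma)$ of a chain $\Gamma$ is the sum of $c$ over its steps.

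\begin{lemma}\label{lem:gauge}
Let $K\ge1$ and $0<\theta<1$. Suppose that $a_n:X\to(0,1]$, $n\ge0$, satisfy $a_0=1$, $a_{n+1}\ge a_n/K$ and $a_{n+j}\le K\theta^ja_n$. Let $c$ be symmetric, with $c(x,y)=|x-y|$ if $|x-y|>1$, and with $c(x,y)$ uniformly comparable to $a_n(x)$ for all other pairs of level $n$. Assume that
\begin{equation}\label{eq:chain}
c(\Gamma)\ge a_n(x)/K\quad\mbox{for every chain $\Gamma$ from $x$ to $X\setminus B(x,r_n)$,}
\end{equation}
for all $x\in X$ and $n\ge0$. Then the infimal cost $\varrho(x,y)$ of chains from $x$ to $y$ is a quasisymmetric metric, $\varrho\le c$, and $\varrho$ is comparable to $c$.
\end{lemma}

\begin{proof}
Clearly $\varrho\le c$. For a pair of level $n$ with $|x-y|\le1$, the reverse bound is \eqref{eq:chain} with $n+1$ in place of $n$.

If $|x-y|>1$, cut a chain from $x$ to $y$ into consecutive blocks, each ending when its distance from its own starting point first exceeds $1$. A complete block of displacement $t\le2$ costs at least $1/K$. If $t>2$, its last step alone costs at least $t-1\ge t/2$. The displacements of the complete blocks add up to at least $\max\{1,|x-y|-1\}$. Hence $\varrho(x,y)\ge|x-y|/(4K)$.

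Put $\varphi(x,r)=a_n(x)$ for $r_{n+1}<r\le r_n$, and $\varphi(x,r)=r$ for $r>1$. By hypothesis, for $r\le R$ the ratio $\varphi(x,r)/\varphi(x,R)$ lies between constant multiples of two fixed positive powers of $r/R$. Since $\varrho(x,y)$ is comparable to $\varphi(x,|x-y|)$, quasisymmetry follows.
\end{proof}

\subsection{The Schramm--Loewner evolution}\label{subsec:SLE}

Let $\gamma$ be chordal $\SLE_\kappa$, $0<\kappa<8$, from $0$ to $\infty$ in the upper half-plane $\Hp$, with filtration $(\cF_t)$. The following facts can be found in \cite{RS} and \cite{Lawler}. The path $\gamma$ is continuous and tends to $\infty$. If $\kappa\le4$, it is injective and meets $\R$ only at $0$. By \cite{Beffara}, its trace has Hausdorff dimension $1+\kappa/8$.

Let $K_t$ be the complement in $\cH$ of the unbounded component of $\cH\setminus\gamma[0,t]$, and let $H_t=\Hp\setminus K_t$. The centered inverse Loewner map $f_t:\Hp\to H_t$ extends continuously to $\cH$, fixes $\infty$, and satisfies $f_t(0)=\gamma(t)$. The set $I_t=f_t^{-1}(K_t)$ is a compact real interval containing $0$, and $f_t(I_t)\subset\gamma[0,t]$. The inverse map $g_t$ is a homeomorphism from $\cH\setminus K_t$ onto $\cH\setminus I_t$.

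If $\tau$ is a stopping time, then on $\{\tau<\infty\}$ we have $\gamma(\tau+t)=f_\tau(\gamma^\tau(t))$, where $\gamma^\tau$ is an $\SLE_\kappa$ independent of $\cF_\tau$. Objects attached to $\gamma^\tau$ carry the superscript $\tau$. Thus $f_{\tau+t}=f_\tau\circ f^\tau_t$.

The next lemma says that the tip can be reached along the recent part of the curve.

\begin{lemma}\label{lem:route}
Let $s$ be a finite stopping time. Almost surely the following holds for all $t>s$. If $\alpha$ is a path in $\cH\setminus K_s$ from a point $w\notin K_t$ to a point of $K_t$, then there is a path $\alpha'$ in $\cH$ from $0$ to $g_t(w)$ with $f_t(\alpha')\subset\alpha\cup\gamma[s,t]$.
\end{lemma}

\begin{proof}
Stop $\alpha$ at its first point in $K_t$. Then $g_s\circ\alpha$ meets $K^s_{t-s}$ exactly at its endpoint $\zeta$. The cluster set of $g_t\circ\alpha$ at that end is a connected subset of $(f^s_{t-s})^{-1}(\zeta)\subset I^s_{t-s}$. A conformal map is not constant on a boundary interval, so the cluster set is a single point $x$. Append to $g_t\circ\alpha$ the real segment from $x$ to $0$. This segment lies in $I^s_{t-s}$, so $f_t$ maps it into $f_s(\gamma^s[0,t-s])=\gamma[s,t]$.
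\end{proof}

We use one quantitative estimate, due to Rezaei and Zhan \cite[Theorem 1.1]{RZ}. Put $\varsigma=1-\kappa/8$. Let $\zeta_0=0,\zeta_1,\ldots,\zeta_k$ be distinct points of $\cH$, and let $l_i=\min_{j<i}|\zeta_i-\zeta_j|$. Then for all $\eps_i>0$,
\begin{equation}\label{eq:RZ}
\Prob\bigl(\gamma\mbox{ meets }B(\zeta_i,\eps_i)\mbox{ for }1\le i\le k\bigr)\le C(k,\kappa)\prod_{i=1}^k(\eps_i/l_i)^\varsigma .
\end{equation}
Their bound is stronger near $\R$, where it involves the exponent $8/\kappa-1\ge\varsigma$.

\subsection{A common setting}\label{subsec:common}

We treat the two processes together when possible. For SLE we put $\Omega=\Hp$ and $d=2$. For Brownian motion $\gamma$ started at $0$ in $\R^d$, $d\ge3$, we put $\Omega=\R^d\setminus\{0\}$ and $\varsigma=1$. The Brownian path tends to $\infty$ and its trace has Hausdorff dimension $2$. It hits a ball of radius $\eps$ with center at distance $\lambda\ge\eps$ with probability $(\eps/\lambda)^{d-2}$. If $d\ge4$, it is injective and its trace has zero Newtonian capacity. See \cite{DEK} and \cite[Chapters 3, 4, 8 and 9]{MP}.

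\begin{lemma}\label{lem:kpoint}
Let $\tau$ be a stopping time. On the event that $\tau<\infty$ and that the balls $B(w_i,\lambda)$, $1\le i\le k$, are pairwise disjoint subsets of $\Omega\setminus\gamma[0,\tau]$, we have
$$
\Prob\bigl(\gamma\mbox{ meets every }B(w_i,\eps)\bigm|\cF_\tau\bigr)\le C_k(\eps/\lambda)^{\varsigma k}.
$$
\end{lemma}

\begin{proof}
We may assume $\eps\le\lambda/2$. For Brownian motion, sum over the $k!$ orders in which the balls can be hit. For SLE, a ball contained in $K_\tau$ is never visited, so assume that all balls lie in $H_\tau$. Put $\zeta_i=g_\tau(w_i)$. Koebe's theorems give $l_i\ge|g_\tau'(w_i)|\lambda/4$ and $g_\tau(B(w_i,\eps))\subset B(\zeta_i,4|g_\tau'(w_i)|\eps)$. Now apply \eqref{eq:RZ} to $\gamma^\tau$.
\end{proof}

\section{Quasisymmetric reduction of dimension}\label{sec:criteria}

This section is deterministic. The first criterion leads to part (a) of Theorems~\ref{thm:SLE} and~\ref{thm:BM}, and the second to part (b).

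\subsection{Curves which are thin at most scales}\label{subsec:thin}

Let $\gamma:[0,\infty)\to\R^d$ be a path with image $X$. Fix $\Lambda\ge100$ and $1<p\le2$.

\begin{definition}\label{def:thin}
Given $b$ and $\lambda>0$, the scale $r_n$ is {\it thin at} $z$ if $\gamma$ has at most $b^{(p-1)/2}$ crossings of $A(z,\Lambda r_n,\Lambda^2r_n)$ and is $(r_{n+1},\lambda r_n)$-separated in $A(z,\Lambda r_n/2,2\Lambda^2r_n)$. It is {\it thin near} $z$ if it is thin at some point of $B(z,r_n)$.
\end{definition}

\begin{theorem}\label{thm:thin}
Put $\delta_p=(p-1)/(4(d+1))$. There is $b_0=b_0(d,p,\Lambda)$ such that the following holds for all $b\ge b_0$ and $\lambda>0$. Suppose that for all but countably many $z\in X$, the set of $n$ for which $r_n$ is not thin near $z$ has upper density less than $\delta_p$. Then $X$ carries a quasisymmetric metric of packing dimension at most $p$.
\end{theorem}

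It is essential that $b_0$ does not depend on $\lambda$. That parameter affects only the quasisymmetry function.

\begin{proof}
We may assume $\lambda=b^{-L}$ with $L\ge1$ an integer. Set
$$
H=3\Lambda^2,\qquad\nu=\lfloor b/(10H)\rfloor,\qquad\omega=b^{-d-1},
$$
and assume $b\ge20H$. Let $V_n$ be a maximal $r_n$-separated subset of $X$. We regard the sets $V_n$ as disjoint. The {\it children} of $v\in V_n$ are the points of $V_{n+1}\cap B(v,Hr_n)$. Call $v$ {\it good} if $r_n$ is thin at some point $z_v\in B(v,10r_n)$, and {\it bad} otherwise.

We declare some children of $v$ to be {\it heavy}. If $v$ is bad, these are all its children in $B(v,5r_n)$. If $v$ is good, then for each crossing of $A(z_v,\Lambda r_n,\Lambda^2r_n)$ and each $1\le i\le\nu$ we mark a point of the crossing at distance $\Lambda r_n+5Hir_{n+1}$ from $z_v$. For each marked point we declare heavy one point of $V_{n+1}$ within $r_{n+1}$ of it. A good vertex thus has at most $b^{(p-1)/2}\nu$ heavy children. In both cases the heavy children lie in $B(v,2\Lambda r_n)$.

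\begin{claim}\label{claim:cuts}
Let $v\in V_n$. A chain from $B(v,3r_n)$ to $X\setminus B(v,Hr_n)$ with steps of length at most $\lambda r_n$ meets $B(w,3r_{n+1})$ for $\nu$ heavy children $w$ of $v$ whose mutual distances exceed $3Hr_{n+1}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:cuts}]
If $v$ is bad, the chain has a point within $r_{n+1}$ of each sphere of radius $3r_n+5Hir_{n+1}$ about $v$, $1\le i\le\nu$. Take nearest points of $V_{n+1}$.

If $v$ is good, pass to a subchain whose endpoints lie on opposite sides of $A(z_v,\Lambda r_n/2,2\Lambda^2r_n)$ and whose other points lie in this annulus. Write its points as $\gamma(t_j)$. By separation, the interval between $t_j$ and $t_{j+1}$ has image of diameter at most $r_{n+1}$. The union of these intervals is an interval, and it contains a crossing of $A(z_v,\Lambda r_n,\Lambda^2r_n)$. The $\nu$ marked points of that crossing are within $r_{n+1}$ of the chain. Take the corresponding heavy children.
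\end{proof}

\noindent{\bf Weights.} Put $a=1$ on $V_0$. Given $a$ on $V_n$ and $w\in V_{n+1}$, consider all $v\in V_n$ of which $w$ is a child. Each such $v$ offers the value $a(v)/\nu$ if $w$ is a heavy child of $v$, and $\omega a(v)$ otherwise. Let $\tilde a(w)$ be the largest value offered. For $w,w'\in V_m$ write $w\sim w'$ if $|w-w'|\le10Hr_m$, and set
$$
a(w)=\max\Bigl\{\tilde a(w),\ \omega\max_{w'\sim w}\tilde a(w')\Bigr\}.
$$
We check by induction that
\begin{equation}\label{eq:harnack}
a(w')\le a(w)/\omega\qquad\mbox{if }w\sim w'.
\end{equation}
Let $w\sim w'\sim w''$ in $V_{n+1}$, and let $v,v''$ realize $\tilde a(w),\tilde a(w'')$. Then $v\sim v''$, so $\tilde a(w'')\le a(v'')\le a(v)/\omega\le\tilde a(w)/\omega^2$. Now $a(w')$ equals either $\tilde a(w')$ or $\omega\tilde a(w'')$ for some such $w''$, and \eqref{eq:harnack} follows in both cases.

By construction, each $w\in V_{n+1}$ has a {\it parent} $v\in V_n$ with $|v-w|\le2Hr_n$ such that
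\begin{equation}\label{eq:parent}
a(w)\le\omega a(v),\quad\mbox{or $w$ is a heavy child of $v$ and }a(w)=a(v)/\nu.
\end{equation}
We fix one parent for each vertex. The ancestor in $V_n$ of any vertex is then within $4Hr_n$ of it.

For $x\in X$ let $v_n(x)$ be a nearest point of $V_n$, and put $a_n(x)=a(v_n(x))$. The vertex $v_{n+1}(x)$ is a child of $v_n(x)$, and the ancestor in $V_n$ of $v_{n+j}(x)$ is related to $v_n(x)$ by $\sim$. Hence
\begin{equation}\label{eq:an}
a_{n+1}(x)\ge\omega a_n(x),\qquad a_{n+j}(x)\le\omega^{-1}\nu^{-j}a_n(x).
\end{equation}

\smallskip
\noindent{\bf The metric.} Put $c(x,y)=\max\{a_n(x),a_n(y)\}$ for pairs of level $n$ with $|x-y|\le1$, and $c(x,y)=|x-y|$ otherwise. We show that for $v\in V_n$,
\begin{equation}\label{eq:annuluscost}
c(\Gamma)\ge\omega^{L+2}a(v)\quad\mbox{if $\Gamma$ joins $B(v,3r_n)$ to $X\setminus B(v,Hr_n)$.}
\end{equation}
Fix $N$, consider only chains whose steps are all longer than $r_N$, and use downward induction on $n$. Stop $\Gamma$ when it first leaves $B(v,Hr_n)$. If some step $(x,y)$ is longer than $r_{n+L}$, which is automatic for $n\ge N$, then \eqref{eq:an} and \eqref{eq:harnack} give
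$$
c(x,y)\ge\omega a_{n+L}(x)\ge\omega^{L+1}a_n(x)\ge\omega^{L+2}a(v).
$$
Otherwise Claim~\ref{claim:cuts} provides $\nu$ heavy children $w$. For each of them, follow $\Gamma$ from a point of $B(w,3r_{n+1})$ until it first leaves $B(w,Hr_{n+1})$. These subchains share no step, because the balls $B(w,Hr_{n+1})$ are disjoint. By induction each costs at least $\omega^{L+2}a(w)\ge\omega^{L+2}a(v)/\nu$. This proves \eqref{eq:annuluscost}.

Applying \eqref{eq:annuluscost} to $v_{n+1}(x)$ yields \eqref{eq:chain}. Thus Lemma~\ref{lem:gauge} provides a quasisymmetric metric $\varrho$.

\smallskip
\noindent{\bf The energy.} For $k\in\N$ let $X_k$ be the set of $z\in X\cap B(0,k)$ such that, for every $N$, at most $\delta_pN+k$ of the scales $r_0,\ldots,r_{N-1}$ fail to be thin near $z$. The sets $X_k$ cover $X$ up to a countable set.

Let $z\in X_k$, and let $w_0,\ldots,w_N=v_N(z)$ be the line of ancestors of $v_N(z)$. Suppose that $w_n$ is bad and $w_{n+1}$ is one of its heavy children. Then $|z-w_n|\le5r_n+4Hr_{n+1}+r_N\le6r_n$, so $r_n$ is not thin near $z$. This happens for at most $\delta_pN+k$ indices $n$.

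For $v\in V_n$ and $w\in V_{n+1}\cap B(v,2Hr_n)$, put $\pi(v,w)=\nu^{-p}$ if $v$ is good and $w$ is a heavy child of $v$, and $\pi(v,w)=\omega$ otherwise. By \eqref{eq:parent},
$$
a(w_N)^p\le\omega^{-\delta_pN-k}\prod_{n<N}\pi(w_n,w_{n+1}).
$$
Moreover, with $C$ and $C'$ depending only on $d$ and $\Lambda$,
$$
\sum_w\pi(v,w)\le b^{(p-1)/2}\nu^{1-p}+Cb^d\omega\le C'b^{-(p-1)/2}.
$$
Note that $\omega^{-\delta_p}=b^{(p-1)/4}$. Choose $b_0$ so that $C'b_0^{-(p-1)/4}\le1/2$. Only finitely many initial vertices $w_0$ occur, so summing over all lines of ancestors gives
\begin{equation}\label{eq:energy}
E_k:=\sum_{N\ge0}\ \sum_{w\in v_N(X_k)}a(w)^p<\infty .
\end{equation}

\smallskip
\noindent{\bf The covering.} For $0<\eps<1$, call a vertex occurring in \eqref{eq:energy} {\it major} if its weight exceeds $\eps$, and {\it minor} otherwise. There are at most $E_k\eps^{-p}$ major vertices. For $z\in X_k$, let $v_{n+1}(z)$ be the first minor vertex in the sequence $(v_j(z))_j$. Then $v=v_n(z)$ is major, and $a(v)\le\eps/\omega$. By \eqref{eq:an}, the set $X\cap B(v,r_n)$, which contains $z$, has $\varrho$-diameter at most a constant times $\eps$. Hence $(X_k,\varrho)$ has upper box dimension at most $p$, and the theorem follows.
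\end{proof}

\subsection{Sets which are rarely flat}\label{subsec:flat}

Let $X\subset\R^d$ and $b\ge10^4$. The scale $r_n$ is {\it flat at} $z$ if some segment of length $r_n/4$ with an endpoint at $z$ lies in $B(X,r_n/\sqrt b)$.

\begin{theorem}\label{thm:flat}
Let $Y$ be the set of points of $X$ at which the indices of the flat scales have upper density at most $1/2$. There are $\theta=\theta(b)>0$ and a quasisymmetric metric $\varrho$ on $X$ such that $\varrho(x,y)\le|x-y|$ and
$$
\dim_H(Y,\varrho)\le\frac{\dim_HY}{1+\theta}.
$$
\end{theorem}

\begin{proof}
Put $\eps=b^{-1/2}$ and define $\omega$ by $e^{40\omega}=1+\eps^2/100$, so that $\omega\le1/(4000b)$. Let $G_n$ be the set of points of $X$ at which $r_n$ is not flat. Define functions on $\R^d$ by
$$
\chi_n=\Bigl(1-\frac{\dist(\cdot,G_n)}{r_{n+1}}\Bigr)_+,\qquad\phi_n=\exp\Bigl(-\omega\sum_{j<n}\chi_j\Bigr),\qquad a_n=r_n\phi_n.
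$$
Let $D_n$ be the length metric on $\R^d$ with density $\phi_n$. The function $\log\phi_n$ is $(2\omega/r_n)$-Lipschitz, and $e^{-\omega}\phi_n\le\phi_{n+1}\le\phi_n$. Hence for $y,y'\in B(x,3r_n)$,
\begin{equation}\label{eq:Dn}
e^{-20\omega}\phi_n(x)|y-y'|\le D_{n+1}(y,y')\le D_n(y,y')\le e^{20\omega}\phi_n(x)|y-y'|.
\end{equation}

\begin{claim}\label{claim:block}
Let $x_0,\ldots,x_m$ be a chain with steps of length at most $r_{n+1}$, in which $x_m$ is the first point at distance at least $3r_n/4$ from $x_0$. Then $D_n(x_0,x_m)\le\sum_iD_{n+1}(x_i,x_{i+1})$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:block}]
Suppose first that every $x_i$ has distance more than $3r_{n+1}$ from $G_n$. Then $\phi_{n+1}=\phi_n$ on $B(x_i,2r_{n+1})$. By \eqref{eq:Dn}, a path from $x_i$ which leaves this ball has $\phi_{n+1}$-length at least $D_n(x_i,x_{i+1})$. So $D_{n+1}$ and $D_n$ agree on each step, and the triangle inequality applies.

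Now suppose that some $x_i$ is within $3r_{n+1}$ of a point $z\in G_n$. By \eqref{eq:Dn}, it suffices to show that the Euclidean length of the chain exceeds $(1+\eps^2/100)|x_m-x_0|$. If it does not, the chain lies in an ellipsoid with foci $x_0,x_m$, and hence within $\eps r_n/10$ of the segment $S=[x_0,x_m]$. Recall that $r_{n+1}\le\eps r_n/100$. Projecting the chain to $S$, we find that $S\subset B(X,\eps r_n/5)$ and that $z$ is within $\eps r_n/5$ of some $z'\in S$. There is a subsegment of $S$ of length $r_n/4$ with an endpoint at $z'$. Translating it by $z-z'$ shows that $r_n$ is flat at $z$, a contradiction.
\end{proof}

Put $c=D_j$ on pairs of level $j$. To verify \eqref{eq:chain} we use auxiliary costs $c_N$, defined on pairs of level $j$ by
$$
c_N=D_N\quad\mbox{if }j\ge N,\qquad c_N=(2-2^{j-N})D_j\quad\mbox{if }j\le N.
$$
We show that for every chain $\Gamma$ ending at $x$ there is a chain $\Gamma'$ with the same endpoints such that
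\begin{equation}\label{eq:coarsen}
c_N(\Gamma')\le c_{N+1}(\Gamma)+50\,\omega\,a_N(x).
\end{equation}
Consider a maximal run of steps of length at most $r_{N+1}$, and let $x'$ be its last point. Cut the run into blocks as in Claim~\ref{claim:block} with $n=N$, followed by a remainder of displacement less than $3r_N/4$. Replace each block and the remainder by a single step, omitting the latter if its endpoints agree. The new steps have level at least $N$. Doing this for all runs defines $\Gamma'$.

We compare $c_N(\Gamma')$ with $c_{N+1}(\Gamma)$. The blocks cause no increase, by the claim. The remainder causes an increase of at most $50\omega a_N(x')$, by \eqref{eq:Dn}. If the run is followed by a step $(x',x'')$, this step has some level $j\le N$, and its cost decreases by
$$
2^{j-N-1}D_j(x',x'')\ge2^{j-N-2}r_{j+1}\phi_j(x')\ge\frac{a_N(x')}{4b}\ge50\,\omega\,a_N(x').
$$
Only a run at the very end of $\Gamma$ is not compensated in this way. This proves \eqref{eq:coarsen}.

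Let $\Gamma$ join $y\notin B(x,r_n)$ to $x$. For large $N$ we have $c_N(\Gamma)\le2c(\Gamma)$. Iterate \eqref{eq:coarsen} down to $N=n$ and use $c_n\ge D_n$. We obtain
$$
e^{-2\omega}a_n(x)\le D_n(x,y)\le2c(\Gamma)+100\,\omega\,a_n(x),
$$
so $c(\Gamma)\ge a_n(x)/4$. Lemma~\ref{lem:gauge} now gives a quasisymmetric metric $\varrho$ with $\varrho(x,y)\le c(x,y)\le|x-y|$.

If $z\in Y$, then $\chi_j(z)=1$ for a set of $j$ of lower density at least $1/2$. Thus $\phi_n(z)\le e^{-\omega n/3}$ for large $n$, and $\varrho(z,y)\le C_z|z-y|^{1+\theta}$ for all $y\in X$, where $\theta=\omega/(3\log b)$. Splitting $Y$ into countably many sets on which $C_z$ is bounded completes the proof.
\end{proof}

\section{Crossings of concentric annuli}\label{sec:crossings}

In this section $\gamma$ is $\SLE_\kappa$ with $0<\kappa<8$, and constants depend only on $\kappa$. Put $h=1/100$. For $k\in\Z$, let $A_k=\cH\cap A(0,e^{\pi k},e^{\pi(k+1)})$, and let $T_k$ be the first time at which $|\gamma|=e^{\pi k}$. Semicircles are closed and centered at $0$.

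\subsection{Major squares}

Let $u$ be continuous on $\cH$ and locally Lipschitz in $\Hp$, with energy $E=\int_\Hp|\nabla u|^2$. Define $\hat u(x,y)=u(e^{\pi(x+iy)})$, and let $u_k$ be the mean of $\hat u$ over $Q_k=[k,k+1]\times[0,1]$. Note that $u_k\to u(0)$ as $k\to-\infty$.

\begin{lemma}\label{lem:major}
There are $E_0>0$ and $C$ such that, if $E\le E_0$, there is a set $\cM\subset\cH$ with the following properties.
\begin{itemize}
\item[(i)] $|u-u_k|\le h$ on $A_k\setminus\cM$.
\item[(ii)] $\sum_k|u_{k+1}-u_k|^2\le CE$, and $|u_{k+1}-u_k|\le h$ for all $k$.
\item[(iii)] $\cM$ misses some ray from $0$ in $\Hp$ and, for every $k$, some semicircle $S_k$ of radius strictly between $e^{\pi k}$ and $e^{\pi(k+1)}$.
\item[(iv)] $\Prob(\gamma\mbox{ meets }\cM)\le CE$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\hat u$ has energy $E$ on $\R\times[0,1]$, so (ii) follows from the Poincar\'e inequality when $E_0$ is small.

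Call a closed dyadic subsquare $Q$ of some $Q_k$, with side length $\ell(Q)$, {\it major} if $\int_Q|\nabla\hat u|^2>c_1\ell(Q)^\varsigma$, and {\it minor} otherwise. Let $\cM$ be the image of the union of all major squares under $(x,y)\mapsto e^{\pi(x+iy)}$. The means of $\hat u$ over a minor square $Q$ and over one of its four children differ by at most $C(c_1\ell(Q)^\varsigma)^{1/2}$. Summing along nested minor squares gives (i), provided the constant $c_1$ is small.

The maximal major squares have disjoint interiors. Summing over them,
$$
\sum\ell(Q)\le\sum\ell(Q)^\varsigma\le E/c_1 .
$$
If $E_0<c_1$, the projections of their union to both axes have measure less than $1$, which gives (iii). The image of $Q$ lies in $B(\zeta,C\ell(Q)|\zeta|)$, where $\zeta$ is the image of its center. Thus (iv) follows from the one-point case of \eqref{eq:RZ}.
\end{proof}

Define the {\it deviation time}
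$$
t_u=\inf\{t>0:\ T_k\le t\le T_{k+1}\mbox{ and }|u(\gamma(t))-u_k|\ge6h\mbox{ for some }k\}.
$$
It is a stopping time, and it is positive because $u$ is continuous at $0$.

\begin{lemma}\label{lem:track}
$\Prob(t_u<\infty)\le CE$.
\end{lemma}

\begin{proof}
We first show that for $m\ge1$,
\begin{equation}\label{eq:return}
\Prob\bigl(\gamma[T_k,\infty)\mbox{ meets }B(0,e^{\pi(k-m)})\bigr)\le C/m .
\end{equation}
For $\kappa\le4$ a much sharper bound is given in \cite{FL}. We may assume that $m$ is large and, by scaling, that $k=0$. Write $T=T_0$ and
$$
v(w)=\min\Bigl\{1,\frac{\log^+(1/|w|)}{\pi m}\Bigr\}.
$$
The function $v\circ f_T$ has energy at most $1/m$. Condition on $\cF_T$ and apply Lemma~\ref{lem:major} to it.

Choose a rational $s<T$ with $v\le h$ on $\gamma[s,T]$. Apply Lemma~\ref{lem:route} to the segment from $2\gamma(T)$ to $\gamma(T)$, and continue the resulting path by the image under $g_T$ of the radial ray from $2\gamma(T)$ to $\infty$. This gives a path from $0$ to $\infty$ on which $v\circ f_T\le h$. It meets every $S_k$, so (i) shows that $v\circ f_T\le3h$ outside $\cM$. The event in \eqref{eq:return} therefore forces $\gamma^T$ to meet $\cM$, and \eqref{eq:return} follows from (iv).

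We return to $u$, and may assume $E\le E_0$. Put $k_0=-\infty$ and $u_{k_0}=u(0)$. As long as it exists, let $k_{i+1}$ be the least $k>k_i$ with $|u_k-u_{k_i}|\ge h$. By (ii), $|u_{k_{i+1}}-u_{k_i}|\le2h$. By the Cauchy--Schwarz inequality,
$$
\sum_{i\ge1}\frac1{k_{i+1}-k_i}\le h^{-2}\sum_k|u_{k+1}-u_k|^2\le CE .
$$
Hence, outside an event of probability $CE$, the curve misses $\cM$ and, for every $i\ge1$, does not meet $B(0,e^{\pi k_i})$ after time $T_{k_{i+1}}$.

Suppose this is so. Let $T_k\le t\le T_{k+1}$, and let $i$ be maximal with $k_i\le k$. If $i\ge2$, then $\gamma(t)\in A_l$ for some $l$ with $k_{i-1}\le l\le k$. If $i\le1$, then either $\gamma(t)\in A_l$ for some $l\le k$, or $\gamma(t)=0$, in which case we take $l=k_0$. In all cases $|u_l-u_k|\le4h$. Thus $|u(\gamma(t))-u_k|\le5h$, and $t_u=\infty$.
\end{proof}

\subsection{Proof of the crossing estimate}

We use an elementary bound. Suppose that each event in an adapted sequence has conditional probability at most $1/16$ given the past. Then
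\begin{equation}\label{eq:half}
\Prob(\mbox{at least half of the first $m$ events occur})\le2^m16^{-m/2}=2^{-m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:crossings}]
Let $R$ be large, put $\Lambda=R^7$, and set
$$
\psi(w)=\frac{\log^+(r/|w-z|)}{\log R}\in[0,\infty].
$$
Let $\Phi(t)$ be the least $n$ such that some path from $0$ to $\infty$ in $\cH$ is a concatenation of $n$ pieces, on each of which $\psi\circ f_t$ is finite and has oscillation at most $1$. The positive real axis shows that $\Phi(0)=1$.

We define stopping times $\tau_i$, starting with $\tau_0=0$. Given $\tau=\tau_i<\infty$, put $\psi_0=\psi(\gamma(\tau))$, and let $u$ be $\psi\circ f_\tau$ truncated to the range $[\psi_0-4,\psi_0+4]$. By conformal invariance, $u$ has energy at most $16\pi/\log R$. Below, $T_k$ and $t_u$ refer to the curve $\gamma^\tau$. Let $t_*$ be the minimum of $t_u$ and the first time $t$ with $|u(\gamma^\tau(t))-\psi_0|=3$, and put $\tau_{i+1}=\tau+t_*$. Call this stage a {\it failure} if $t_*=t_u<\infty$. We fix $R\ge2$ so large that Lemma~\ref{lem:major} applies and that, by Lemma~\ref{lem:track}, a failure has conditional probability at most $1/16$.

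\begin{claim}\label{claim:Phi}
If $t_*<\infty$, then $\Phi(\tau_{i+1})\le\Phi(\tau_i)+1$. If moreover the stage is not a failure, then $\Phi(\tau_{i+1})\le\Phi(\tau_i)-1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:Phi}]
Choose $k$ with $T_k<t_*\le T_{k+1}$. Let $\beta$ be a path realizing $\Phi(\tau)$. Let $\zeta$ be its last point on $S_{k+1}$, and let $\beta'$ be the part of $\beta$ from there on. Then $\beta'$ is disjoint from $K^\tau_{t_*}$.

Let $\alpha$ start at $\zeta$, follow $S_{k+1}$ to the ray of Lemma~\ref{lem:major}(iii), follow the ray to $S_{k-1}$, and follow $S_{k-1}$ to a point of $\gamma^\tau[T_{k-1},T_k]$. Then $\alpha$ misses $K^\tau_{T_{k-1}}$. We have $|u-u_k|\le2h$ on $\alpha$. Since $t_*\le t_u$, we also have $|u-u_k|\le7h$ on $\gamma^\tau[T_{k-1},t_*]$. Therefore
\begin{equation}\label{eq:quarter}
|u-u(\gamma^\tau(t_*))|\le1/4\qquad\mbox{on }\alpha\cup\gamma^\tau[T_{k-1},t_*].
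\end{equation}
In particular $|u-\psi_0|<4$ on this set, so $u=\psi\circ f_\tau$ there.

Lemma~\ref{lem:route}, applied to $\gamma^\tau$, now gives a path from $0$ to $g^\tau_{t_*}(\zeta)$ on which $\psi\circ f_{\tau_{i+1}}$ has oscillation at most $1/2$. Continue it by $g^\tau_{t_*}\circ\beta'$. We see that $\Phi(\tau_{i+1})$ exceeds the number of pieces of $\beta'$ by at most one. This proves the first assertion.

If the stage is not a failure, then $|\psi(f_\tau(\zeta))-\psi_0|\ge11/4$ by \eqref{eq:quarter}. So the first two pieces of $\beta$ end before $\zeta$ is reached, and $\beta'$ has at most $\Phi(\tau)-2$ pieces.
\end{proof}

Since $\Phi\ge1=\Phi(0)$, the claim shows that on $\{\tau_m<\infty\}$ at least half of the first $m$ stages are failures. By \eqref{eq:half}, $\Prob(\tau_m<\infty)\le2^{-m}$.

Between $\tau_i$ and $\tau_{i+1}$ the oscillation of $\psi\circ\gamma$ is at most $6$. Along a crossing it equals $7$. So every crossing counted by $\cN(z,r)$ contains some $\tau_i$, $i\ge1$, in its interior. Distinct crossings have disjoint interiors. Hence $\cN(z,r)\ge m$ implies $\tau_m<\infty$.
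\end{proof}

\begin{lemma}\label{lem:BMcrossings}
For Brownian motion in $\R^d$, $d\ge3$, the estimate \eqref{eq:crossings} holds with $\Lambda=100$ whenever $B(z,r)\subset\Omega$.
\end{lemma}

\begin{proof}
At time $0$, and at the end of each crossing, the conditional probability that there is a next crossing and that it is directed inward is at most $\Lambda^{2-d}\le1/16$. At least half of the first $m$ crossings are directed inward. Apply \eqref{eq:half}.
\end{proof}

\section{Applications to SLE and Brownian motion}\label{sec:applications}

Let $\gamma$ be one of the processes of Section~\ref{subsec:common}, let $X$ be its trace, and let $\Lambda$ be as in \eqref{eq:crossings}. We speak of the {\it simple case} if $\gamma$ is $\SLE_\kappa$ with $\kappa\le4$ or Brownian motion with $d\ge4$.

\subsection{A single scale}

Suppose that $B(z,\Lambda^3r)\subset\Omega$. Put $W=A(z,r/\Lambda,\Lambda^2r)$, and let $W'$ be the interior of $A(z,r/\Lambda^2,\Lambda^3r)$. Set $\sigma_0=0$. The $i$th {\it visit} begins at the first time $\tau_i\ge\sigma_{i-1}$ at which $\gamma$ is in $W$, and ends at the first later time $\sigma_i$ at which $\gamma$ is outside $W'$. Note that $\gamma(\tau_i)\in\partial W$.

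Let $\cN_5(z,r)$ be the total number of crossings of the five annuli of ratio $\Lambda$ which make up the closure of $W'$. Each visit ends with such a crossing, so there are at most $\cN_5(z,r)$ visits. We consider two properties of the pair $(z,r)$.
\begin{itemize}
\item[(L)] No radial segment $\{z+te:r\le t\le2r\}$, $|e|=1$, lies in $B(X,\lambda r)$.
\item[(S)] $\gamma$ is $(\rho r,\lambda r)$-separated in $A(z,r/2,2\Lambda r)$.
\end{itemize}

\begin{proposition}\label{prop:visit}
Let {\rm(P)} be either {\rm(L)} or, in the simple case, {\rm(S)} with a given $\rho>0$. For all $M\ge1$ and $q>0$ there is $\lambda>0$, independent of $z$ and $r$, for which there are events $F_i\subset\{\tau_i<\infty\}$, $1\le i\le M$, such that
\begin{itemize}
\item[(i)] $F_i\in\cF_{\sigma_i}$ and $\Prob(F_i\mid\cF_{\tau_i})\le q$;
\item[(ii)] if there are at most $M$ visits and no $F_i$ occurs, then {\rm(P)} holds.
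\end{itemize}
\end{proposition}

By scaling we take $r=1$ in the proofs.

\begin{proof}[Proof for {\rm(L)}]
We choose $1/4=\lambda_0\ge\lambda_1\ge\cdots\ge\lambda_M=\lambda$ inductively. Let $L_i$ be the statement that every radial segment meets $B(\gamma[0,\sigma_i],\lambda_i)$ in length at most $i/(2M)$. Let $F_i$ be the event that $\tau_i<\infty$, that $L_{i-1}$ holds, and that $L_i$ fails. Outside the visits, $\gamma$ stays at distance more than $1/2$ from all radial segments. So $L_0$ holds, and (ii) follows.

To obtain (i), let $\lambda_i=\eps\le\lambda_{i-1}/2$, and fix an $(\eps/2)$-net of $O(\eps^{1-d})$ directions. On $F_i$, the radial segment $S$ in one of these directions meets $B(\gamma[0,\sigma_i],2\eps)$ in length more than $i/(2M)$. The set $U=S\setminus B(\gamma[0,\tau_i],\lambda_{i-1})$ is determined by $\cF_{\tau_i}$, and $Z=U\cap B(X,2\eps)$ has length more than $1/(2M)$.

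Fix an integer $k>d/\varsigma$ and put $\mu=1/(8Mk)$. The $k$-tuples in $Z^k$ with mutual distances greater than $\mu$ form a set of measure at least $(4M)^{-k}$. On the other hand, by Lemma~\ref{lem:kpoint} and Fubini's theorem, for a fixed $S$ this measure has conditional expectation at most $C_k(2\eps/\min\{\lambda_{i-1},\mu/2\})^{\varsigma k}$. Markov's inequality and a sum over the net give $\Prob(F_i\mid\cF_{\tau_i})=O(\eps^{\varsigma k+1-d})$. This is at most $q$ for small $\eps$.
\end{proof}

For (S) we put $\mu=1/(4M)$ and assume, as we may, that $\rho\le\mu/10$. Let
$$
W_i=A\bigl(z,\tfrac12-(M-i)\mu,\ 2\Lambda+(M-i)\mu\bigr),\qquad0\le i\le M.
$$
Then $W_{i-1}=B(W_i,\mu)$, and $W_0\subset W$ has distance more than $1/5$ from $\partial W$.

\begin{proof}[Proof for {\rm(S)} and Brownian motion]
Call the $i$th visit {\it regular} if $\gamma|_{[\tau_i,\sigma_i]}$ is $(\rho,\lambda)$-separated in $\R^d$ and the set $Y_i=B(\gamma[\tau_i,\sigma_i],\lambda)$ has Newtonian capacity at most $q'$. Given $\cF_{\tau_i}$, the visit has one of two laws, up to a rotation about $z$. It is almost surely injective, with image of zero capacity. Capacity is continuous along decreasing sequences of compact sets. So for each $q'>0$ there is $\lambda\le\rho$ such that a visit is regular with conditional probability at least $1-q/2$.

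Let $F_i$ be the event that $\tau_i<\infty$, that all earlier visits are regular, and that the $i$th visit either is not regular or meets $Y_l\cap B(W_0,\lambda)$ for some $l<i$. Brownian motion started at distance at least $1/10$ from a compact set $Y$ hits it with probability at most $C\Capa Y$. Hence $\Prob(F_i\mid\cF_{\tau_i})\le q/2+CMq'$, which gives (i) for small $q'$.

Under the hypothesis of (ii), all visits are regular. Two times whose images are within $\lambda$ of each other, with one image in $W_M$, then belong to the same visit. Thus (S) holds.
\end{proof}

\begin{proof}[Proof for {\rm(S)} and SLE]
We choose $\rho=\lambda_0\ge\lambda_1\ge\cdots\ge\lambda_M=\lambda$ inductively. Let $F_i$ be the event that $\tau_i<\infty$, that $\gamma|_{[0,\tau_i]}$ is $(\rho,\lambda_{i-1})$-separated in $W_{i-1}$, and that $\gamma|_{[0,\sigma_i]}$ is not $(\rho,\lambda_i)$-separated in $W_i$. Outside the visits $\gamma$ stays at distance more than $1/5$ from $W_0$, so (ii) holds.

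To choose $\lambda_i$, write $\tau=\tau_i$, $P=\gamma[0,\tau]$, $f=f_\tau$, $g=g_\tau$ and $\ell=\lambda_{i-1}$. We condition on a past which is $(\rho,\ell)$-separated in $W_{i-1}$. All constants below are independent of this past.

\smallskip
\noindent{\bf Step 1: the future stays away from the past.} Let $x\in P\cap B(W_i,\mu/2)$, and let $\alpha$ be the smallest subarc of $P$ containing $P\cap B(x,\ell/2)$. By separation, $\alpha\subset B(x,\rho)\subset W_{i-1}$. The set $f^{-1}(\alpha)$ consists of an interval $[x_1,x_2]\subset(0,\infty)$ and an interval in $(-\infty,0)$.

We claim that every crosscut of $\Hp$ from $[x_1,x_2]$ to $(-\infty,0]$ has image $\xi$ of diameter at least $\ell$. Suppose not. The endpoints $y\in\alpha$ and $y'$ of $\xi$ then both lie on $P$. Together with the subarc of $P$ between them, $\xi$ forms a Jordan curve $J\subset B(y,\rho)$. Let $P'$ be the part of $P$ from the later of $y,y'$ to $\gamma(\tau)$. The tip $\gamma(\tau)$ is outside $B(y,\rho)$, so $P'$ lies in the exterior of $J$, apart from its initial point. The exterior of $J$ with $P'$ removed is an unbounded domain $D$. The bounded side of the crosscut is mapped by $f$ onto a bounded domain $D_0$ with $\gamma(\tau)\in\partial D_0\subset J\cup P'$. So $D$ meets $D_0$ but not $\partial D_0$. This forces $D\subset D_0$, which is absurd.

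Using the Euclidean metric restricted to $B(x,\rho+\ell)$, we conclude that the extremal distance in $\Hp$ between $[x_1,x_2]$ and $(-\infty,0]$ is at least $\ell^2/(\pi(\rho+\ell)^2)$. Hence $x_2\le Kx_1$ for some $K=K(\rho/\ell)$. The same holds for the interval on the negative axis.

Let $w\in H_\tau$ be within $\ell'$ of $P\cap B(x,\ell/4)$, where $\ell'$ is small. By Beurling's estimate, $\alpha$ has harmonic measure at least $1-\eps$ as seen from $w$, where $\eps=C(\ell'/\ell)^{1/2}\le1/3$. So one of the two intervals, say $[x_1,x_2]$, has harmonic measure at least $1/3$ as seen from $g(w)$. Then $g(w)/x_1$ belongs to the set $Z_\eps$ of points of $\Hp$ from which $[1,K]$ has harmonic measure at least $1/3$ and $[K,2K]$ has harmonic measure at most $\eps$.

The closures of the sets $Z_\eps$ are compact, and they decrease to a subset of $[1,K]$ as $\eps\to0$. The closed trace of $\gamma^\tau/x_1$ has the law of $X$, and it misses $[1,K]$ because $\kappa\le4$. So the probability that it meets $Z_\eps$ tends to $0$ with $\eps$.

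The set $P\cap B(W_i,\mu/2)$ is covered by a bounded number of balls $B(x,\ell/4)$ as above. We can therefore fix $\ell'\le\ell$ such that, with conditional probability at least $1-q/2$,
\begin{equation}\label{eq:away}
\dist(\gamma(t),\partial H_\tau)\ge\ell'\quad\mbox{whenever }t>\tau\mbox{ and }\gamma(t)\in B(W_i,\mu/4).
\end{equation}

\smallskip
\noindent{\bf Step 2: the future is separated.} Cover $\{w\in W_i\cap H_\tau:\dist(w,\partial H_\tau)\ge\ell'\}$ by a bounded number of discs $B(w_j,\ell'/40)$ centered in this set. Put $B_j=B(w_j,\ell'/20)$ and $\zeta_j=g(w_j)$. By the Schwarz lemma, $g(B_j)\subset B(\zeta_j,\tfrac12\Imag\zeta_j)$. By \eqref{eq:RZ} there is $\theta>0$ such that, with probability at least $1-q/4$, the curve misses all $B_j$ with $\Imag\zeta_j\le\theta|\zeta_j|$.

Consider the remaining $j$. Since $\ell'\le\dist(w_j,\partial H_\tau)\le2\Lambda^2$, Koebe's theorems show that $g/|\zeta_j|$ is $K'$-bi-Lipschitz on $B_j$, with $K'=K'(\theta,\ell',\Lambda)$. Each curve $\gamma^\tau/|\zeta_j|$ is a time change of an $\SLE_\kappa$, so it is almost surely injective and tends to $\infty$. By compactness, there is a deterministic $\lambda_i\le\ell'/100$ such that, with probability at least $1-q/4$, all these curves are $(\ell'/(100K'),K'\lambda_i)$-separated in $B(0,2)$.

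Suppose that \eqref{eq:away} and the last two events hold. Let $\gamma(s)\in W_i$ and $|\gamma(s)-\gamma(t)|\le\lambda_i$. If $s,t\le\tau$, the arc between these points has diameter at most $\rho$ by assumption. By \eqref{eq:away}, the only other possibility is $s,t>\tau$. Then $\gamma(s)\in B(w_j,\ell'/40)$ for one of the remaining $j$, and $\gamma(t)\in B_j$. The image under $g/|\zeta_j|$ of the arc between them has diameter at most $\ell'/(100K')$. Followed from $\gamma(s)$, the arc therefore stays within $\ell'/100$ of $\gamma(s)$ as long as it is in $B_j$. So it never leaves $B_j$, and its diameter is at most $\rho$. Thus $F_i$ does not occur, which proves (i).
\end{proof}

\subsection{Most scales at every point}

\begin{proposition}\label{prop:density}
Let {\rm(P)} be as in Proposition~\ref{prop:visit}. Let $b=\Lambda^m$ with $m\ge5$ an integer, let $0<\delta<1$, and let $M\in\N$ satisfy $2^{M\delta/2}\ge b^{d+1}$. There is $0<\lambda\le1$ such that the following holds almost surely. For every $z\in\Omega$, and for all $n$ outside a set of upper density at most $\delta$, there is $z'\in B(z,\lambda r_n)$ such that
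\begin{equation}\label{eq:goodscale}
\cN_5(z',\Lambda r_n)\le M\quad\mbox{and {\rm(P)} holds for }(z',\Lambda r_n).
\end{equation}
\end{proposition}

\begin{proof}
Choose $q$ with $2(Mq)^{\delta/2}\le b^{-d-1}$, and take $\lambda$ from Proposition~\ref{prop:visit}. Fix a compact set $Z\subset\Omega$ and $n_0$ with $B(Z,\Lambda^4r_{n_0})\subset\Omega$. Let $z'\in Z$, and consider the indices $n_0\le n<N$. The corresponding open annuli $W'$ are pairwise disjoint.

We have $\sum_n\cN_5(z',\Lambda r_n)\le\cN(z',\Lambda^4r_{n_0})$. By Theorem~\ref{thm:crossings} or Lemma~\ref{lem:BMcrossings}, the probability that $\cN_5(z',\Lambda r_n)>M$ for at least $\delta N/2$ indices is at most $2^{-M\delta N/2}\le b^{-(d+1)N}$.

Next let $J$ be a set of indices, and select for each $n\in J$ one of the first $M$ visits at that scale. The selected visits do not overlap in time. Conditioning at their starting times in chronological order, we see that the corresponding events $F_i$ all occur with probability at most $q^{\#J}$. Hence the probability that every $n\in J$ satisfies the first condition in \eqref{eq:goodscale} but not the second is at most $(Mq)^{\#J}$. The probability that this happens for at least $\delta N/2$ indices is at most $2^N(Mq)^{\delta N/2}\le b^{-(d+1)N}$.

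An $r_N$-net of $Z$ has $O(b^{dN})$ points. By the Borel--Cantelli lemma, almost surely, for all large $N$ and all points $z'$ of this net, \eqref{eq:goodscale} fails for at most $\delta N$ of the indices $n_0\le n<N$. Each $z\in Z$ is within $r_N$ of such a point, and $r_N\le\lambda r_n$ for all but a bounded number of $n<N$. Exhausting $\Omega$ by compact sets finishes the proof.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:SLE}(a) and \ref{thm:BM}(a)]
Fix $1<p\le2$. Put $\delta=\delta_p/2$, $b=\Lambda^m$ and $M=\lfloor b^{(p-1)/2}\rfloor$. For large $m$ we have $b\ge b_0(d,p,\Lambda)$ and $2^{M\delta/2}\ge b^{d+1}$. Apply Proposition~\ref{prop:density} to (S) with $\rho=1/(\Lambda b)$. Condition \eqref{eq:goodscale} implies that $r_n$ is thin at $z'$, and hence thin near $z$.

In the simple case $X\setminus\Omega=\{0\}$. So Theorem~\ref{thm:thin} applies, and almost surely $\Cdim_PX\le p$. Let $p\to1$ along a sequence. Every homeomorphic image of $X$ is connected and has more than one point, so $1\le\Cdim_HX\le\Cdim_PX\le1$.
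\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:SLE}(b) and \ref{thm:BM}(b)]
Apply Proposition~\ref{prop:density} to (L), with base $\Lambda^5$, with $\delta=1/8$, and with $M$ large. Put $s_j=\Lambda^{1-5j}$. Translating segments from $z$ to $z'$, we obtain a deterministic $\lambda>0$ with the following property. Almost surely, for every $z\in\Omega$, the set $J_z$ of those $j$ for which some segment $\{z+te:s_j\le t\le2s_j\}$, $|e|=1$, lies in $B(X,\lambda s_j/2)$ has upper density at most $1/8$.

Now take $b=\Lambda^{20m}$, with $m$ so large that $b^{-1/4}\le\lambda/2$. For $4mn<j\le4mn+m$ we have $b^{-1/4}r_n\le s_j\le r_n/8$. If $r_n$ is flat at $z$, these $m$ indices therefore all belong to $J_z$. So at every point of $X\cap\Omega$ the indices of the flat scales have upper density at most $1/2$.

Let $\varrho$ and $\theta=\theta(b)$ be given by Theorem~\ref{thm:flat}. The set $X\setminus\Omega$ lies in a line, and $\varrho(x,y)\le|x-y|$. Consequently
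$$
\Cdim_HX\le\dim_H(X,\varrho)\le\max\Bigl\{1,\frac{\dim_HX}{1+\theta}\Bigr\}.
$$
Almost surely $\dim_HX$ equals $1+\kappa/8$ for SLE and $2$ for Brownian motion. The right hand side is thus a constant strictly smaller than $\dim_HX$.
\end{proof}

\end{document}
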